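\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definitions}[lemma]{Definitions}
\newtheorem{construction}[lemma]{Construction}
\newtheorem{problem}[lemma]{Problem}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cu}{\precsim_C}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\LDF}{LDF}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{im}

\begin{document}
\title[The Blackadar--Handelman conjectures]{The Blackadar--Handelman conjectures on dimension functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

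\begin{abstract}
We settle the two conjectures of Blackadar and Handelman on the dimension functions of a unital C$^*$-algebra. The dimension functions always form a Choquet simplex, while the lower semicontinuous ones need not be dense among them, even for a simple AH algebra with a unique trace. The first result comes from expressing Cuntz comparison through its ring-theoretic counterpart. We also show that every Sylvester rank function on an algebra over a field, and so every dimension function, is induced from a von Neumann regular ring. This answers a question of Schofield.
\end{abstract}

\maketitle

\section*{Introduction}

Dimension functions were introduced by Cuntz \cite{Cu} as a substitute, in a general C$^*$-algebra, for the rank of a matrix. For a unital C$^*$-algebra $A$ they form a compact convex set $\DF(A)$. Blackadar and Handelman \cite{BH} identified the subset $\LDF(A)$ of lower semicontinuous dimension functions with the set of normalized $2$-quasitraces. In the same paper, published in 1982, they conjectured that $\DF(A)$ is always a Choquet simplex, and that $\LDF(A)$ is always dense in $\DF(A)$.

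Both conjectures have been verified under regularity hypotheses. The simplex conjecture was proved by Perera for algebras of real rank zero and stable rank one \cite{Pe}, and it is known for certain continuous fields \cite{ABPP}. Brown, Perera and Toms proved both conjectures for simple, exact, finite, $\mathcal Z$-stable algebras \cite{BPT}. The closest results to ours are those of Antoine, Perera, Robert and Thiel, who obtained the simplex conjecture for stable rank one \cite{APRT}, and of De Silva, who obtained density for algebras with finite radius of comparison or almost unperforated Cuntz semigroup \cite{DS}. To our knowledge, neither conjecture had been decided in general. We prove that the first is true for every unital C$^*$-algebra and that the second is false.

We state our main step in terms of a relation used by Aranda Pino, Goodearl, Perera and Siles Molina \cite{AGPS}. In order to define pure infiniteness for rings, they replaced Cuntz comparison, which involves a limit, by the exact factorization $x=\alpha y\beta$. We apply their relation to the C$^*$-algebra itself, regarded as a ring. The functions that respect it and satisfy one further axiom are the Sylvester rank functions. Hung and Li showed that these include all dimension functions, and that the inclusion can be proper \cite{HL}. The advantage of the larger set is that it can be studied in an abelian category, where refinement is available without any hypothesis on $A$.

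In Section 2 we check that the Sylvester rank functions on any ring form a simplex, following the approach of Crawley-Boevey \cite{CB} to integer-valued functions. The main step is taken in Section 3. There we prove that a Cuntz subequivalence between $x$ and $y$ yields an exact factorization of $k$ copies of $x$ through $k+1$ copies of an element Cuntz equivalent to $y$ (Theorem \ref{exact}). In Section 4 we deduce that $\DF(A)$ is a face of the simplex of rank functions, and hence a simplex (Theorem \ref{simplex}).

Section 5 deals with density. Using the method of Villadsen \cite{Vi}, we construct a simple AH algebra with exactly one lower semicontinuous dimension function, but with more than one dimension function (Theorem \ref{notdense}).

In Section 6 we return to rings. Schofield proved that a Sylvester rank function with values in $\frac1n\mathbb Z$, on an algebra over a field, is induced from a simple artinian ring. He raised the question whether real-valued ones are induced from von Neumann regular rings (see \cite[Chapter 7]{Sch} and \cite[Section 5]{JZ}). The category used in Section 2 gives a short affirmative answer (Theorem \ref{regular}).

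\section{Preliminaries}

Rings and C$^*$-algebras are unital, modules are left modules, and matrices may be rectangular.

\begin{definitions}
Let $x$ and $y$ be matrices over a ring $R$. Following \cite[Section 2]{AGPS}, write $x\precsim y$ if $x=\alpha y\beta$ for some matrices $\alpha,\beta$ over $R$. We denote the block sum by $x\oplus y$, and the block sum of $k$ copies of $x$ by $k\cdot x$.

Over a C$^*$-algebra, write $x\cu y$ if $x$ is a norm limit of matrices $\alpha_iy\beta_i$. This is \emph{Cuntz subequivalence}. Both relations are transitive, are compatible with block sums, and are unaffected by adding zero rows or columns.
\end{definitions}

We use three standard facts about a C$^*$-algebra $B$. See \cite{Cu} and \cite[Proposition 2.4]{Ro} for the first two, and \cite[Proposition 1.4.5]{Ped} for the third.
\begin{enumerate}[{\rm (C1)}]
\item For $x\in B$ and $t>0$ we have $x\cu |x|^t\cu x$. For $b\in B_+$ and $z\in\overline{bBb}$ we have $z\cu b$.
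\item If $a,b\in B_+$, $a\cu b$ and $\varepsilon>0$, then $(a-\varepsilon)_+=x^*x$ for some $x\in\overline{bB}$.
\item If $x\in B$ and $x^*x\le h$, then $x=uh^{1/4}$ for some $u\in B$.
\end{enumerate}

\begin{definitions}
A \emph{dimension function} on a C$^*$-algebra $A$ is a map $d$ from the matrices over $A$ to $[0,\infty)$ such that $d(1)=1$, $d(x\oplus y)=d(x)+d(y)$, and $d(x)\le d(y)$ whenever $x\cu y$. With the topology of pointwise convergence, these form the compact convex set $\DF(A)$. Those that are lower semicontinuous on each $\MM_n(A)$ form $\LDF(A)$.

Equivalently, $\DF(A)$ is the state space of $K_0^*(A)$, the Grothendieck group of the Cuntz classes $[x]$ \cite{Cu,BH}. Its order-unit is $[1]$, and $[x]\le[y]$ in this group if and only if $x\oplus z\cu y\oplus z$ for some $z$.
\end{definitions}

\begin{definitions}
A \emph{rank function} on a ring $R$ (in full, a Sylvester matrix rank function) is a map $\rk$ from the matrices over $R$ to $[0,\infty)$ such that
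\begin{enumerate}[{\rm (R1)}]
\item $\rk(x)\le\rk(y)$ whenever $x\precsim y$;
\item $\rk(x\oplus y)=\rk(x)+\rk(y)$;
\item $\rk\left(\begin{smallmatrix}x&z\\0&y\end{smallmatrix}\right)\ge\rk(x)+\rk(y)$.
\end{enumerate}
It is \emph{normalized} if $\rk(1)=1$. The normalized rank functions form a compact convex set $\PP(R)$. Every nonzero rank function is a multiple of a unique normalized one.

A \emph{module rank function} is a map $\dim$ from the isomorphism classes of finitely presented $R$-modules to $[0,\infty)$ which is additive on direct sums and satisfies
\begin{equation}\label{modrank}
\dim M_3\le\dim M_2\le\dim M_1+\dim M_3
\end{equation}
for every exact sequence $M_1\to M_2\to M_3\to0$.
\end{definitions}

The formula
\begin{equation}\label{dictionary}
\dim(R^n/R^mx)=n\rk(1)-\rk(x)\qquad(x\in\MM_{m,n}(R))
\end{equation}
gives an isomorphism between the cone of rank functions and the cone of module rank functions (see \cite[Chapter 7]{Sch} or \cite[Section 5]{JZ}).

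A cone $C$ is ordered by declaring $c\le c'$ when $c'-c\in C$. A compact convex base of $C$ is a \emph{Choquet simplex} if $C$ is a lattice in this order, for which it suffices that any two elements of $C$ have an infimum \cite[Chapter 10]{Go}. We count the empty set as a simplex.

\section{The simplex of rank functions}

For a ring $R$, let $\F(R)$ be the category of finitely presented additive functors from finitely presented $R$-modules to abelian groups. It is abelian, exactness is tested objectwise, and the representable functors $(M,-)$ are projective \cite{Au}. Each $F\in\F(R)$ has a resolution
\begin{equation}\label{res}
0\to(M_3,-)\to(M_2,-)\to(M_1,-)\to F\to0
\end{equation}
induced by an exact sequence $M_1\to M_2\to M_3\to0$. Conversely, every such sequence gives an object $F$ in this way.

By a \emph{length function} on an abelian category we mean a map from its objects to $[0,\infty)$ that is additive on short exact sequences. The integer-valued form of the next lemma is due to Crawley-Boevey \cite{CB}, and the proof is the same.

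\begin{lemma}\label{length}
The formula $\dim M=\ell\big((M,-)\big)$ gives an isomorphism from the cone of length functions on $\F(R)$ to the cone of module rank functions on $R$.
\end{lemma}

\begin{proof}
Given $\ell$, the resolution \eqref{res} shows that $\dim M_3\le\dim M_2$ and
\begin{equation}\label{euler}
\ell(F)=\dim M_1-\dim M_2+\dim M_3 .
\end{equation}
Hence $\dim$ satisfies \eqref{modrank} and determines $\ell$. Conversely, given $\dim$, define $\ell$ by \eqref{euler}. This is independent of the resolution by Schanuel's lemma and Yoneda's lemma. It is additive by the horseshoe lemma, and nonnegative by \eqref{modrank}.
\end{proof}

\begin{proposition}\label{lattice}
For any ring $R$, any two rank functions on $R$ have an infimum in the cone of rank functions. Thus $\PP(R)$ is a Choquet simplex.
\end{proposition}

\begin{proof}
By \eqref{dictionary} and Lemma \ref{length} we may work with length functions on $\F(R)$, for which the order of the cone is the pointwise order. Given $\ell_1$ and $\ell_2$, set $\mu(F)=\min\{\ell_1(F),\ell_2(F)\}$. Note that $\mu(F)\ge\mu(F')+\mu(F/F')$ whenever $F'\subseteq F$. In the manner of the Riesz--Kantorovich formula, define
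$$\ell(F)=\inf\sum_{j=1}^r\mu(F_j/F_{j-1}),$$
where the infimum is over all finite filtrations $0=F_0\subseteq\dots\subseteq F_r=F$.

Let $F'\subseteq F$. Joining a filtration of $F'$ to one of $F/F'$ gives $\ell(F)\le\ell(F')+\ell(F/F')$. On the other hand, a filtration $(F_j)$ of $F$ induces filtrations of $F'$ and $F/F'$, with exact sequences
$$0\to\frac{F_j\cap F'}{F_{j-1}\cap F'}\to\frac{F_j}{F_{j-1}}\to\frac{F_j+F'}{F_{j-1}+F'}\to0 .$$
Applying $\mu$ and summing gives the reverse inequality, so $\ell$ is a length function.

The trivial filtration shows that $\ell\le\ell_1,\ell_2$. Any length function below both $\ell_1$ and $\ell_2$ is below $\mu$, and hence, being additive, below $\ell$.
\end{proof}

\section{Cuntz comparison and exact factorization}

For stable rank one, Coward, Elliott and Ivanescu showed that a Cuntz subequivalence can be implemented by an embedding of Hilbert modules \cite{CEI}. We obtain such an embedding for all C$^*$-algebras, at the cost of one spare copy of the target. The rotation below is the usual one for making equivalent elements approximately unitarily equivalent in $2\times2$ matrices. The point is that a single spare row can be reused for any number of copies.

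Fix a C$^*$-algebra $B$, an element $b\in B_+$ and an integer $k\ge1$. Set $I=\overline{bB}$ and $D=\overline{bBb}$, and let $\U$ be the group of unitaries in $1+\MM_{k+1}(D)$. It acts isometrically on $\MM_{k+1,k}(I)$ by left multiplication. For $x\in I$, let $\hat x\in\MM_{k+1,k}(I)$ be the matrix $k\cdot x$ with a zero row added at the bottom.

\begin{lemma}\label{rotate}
If $x,y\in I$ and $x^*x=y^*y$, then $\hat x$ lies in the closure of $\U\hat y$.
\end{lemma}

\begin{proof}
Put $c=x^*x$. Suppose that $\xi,\eta\in\MM_{2,1}(I)$ satisfy $\xi^*\xi=\eta^*\eta=c$ and $\xi^*\eta=0$. For $\delta>0$, set $e=c(c+\delta)^{-1}$ and
$$T=\eta(c+\delta)^{-1}\xi^*-\xi(c+\delta)^{-1}\eta^*\in\MM_2(D).$$
Then $T^*=-T$, $T\xi=\eta e$ and $T\eta=-\xi e$. Consequently,
$$\exp(\tfrac\pi2T)\,\xi=\xi\cos(\tfrac\pi2e)+\eta\sin(\tfrac\pi2e).$$
As $\delta\to0$, both $c^{1/2}\cos(\frac\pi2e)$ and $c^{1/2}(1-\sin(\frac\pi2e))$ tend to zero in norm, so the right-hand side tends to $\eta$.

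Apply this first to the columns $\binom y0$ and $\binom0y$, and then to $\binom0y$ and $\binom x0$. We find that $\binom x0$ is a limit of columns $U\binom y0$, with $U$ a unitary in $1+\MM_2(D)$.

Now consider a $(k+1)\times k$ matrix that vanishes off the diagonal and has diagonal entries in $I$, the $j$-th being $y$. Its rows $j$ and $k+1$ are zero outside column $j$. Letting the unitaries $U$ act on these two rows, we see that the matrix obtained by replacing that entry with $x$ lies in the closure of its $\U$-orbit. Doing this for $j=1,\dots,k$ in turn leads from $\hat y$ to $\hat x$.
\end{proof}

\begin{proposition}\label{embed}
If $a\in B_+$ and $a\cu b$, there is $X\in\MM_{k+1,k}(I)$ such that $X^*X=k\cdot a$.
\end{proposition}

\begin{proof}
For $i\ge1$, put $c_i=(a-4^{-i})_+$ and use (C2) to choose $x_i\in I$ with $x_i^*x_i=c_i$. Let $h_i$ be the continuous function that vanishes for $t\le4^{-i}$ and equals $\big((t-4^{-i})/(t-4^{-i-1})\big)^{1/2}$ for $t>4^{-i}$. The element $y_i=x_{i+1}h_i(a)\in I$ satisfies $y_i^*y_i=c_i$ and
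$$\|x_{i+1}-y_i\|=\|c_{i+1}^{1/2}-c_i^{1/2}\|\le2^{-i}.$$
By Lemma \ref{rotate}, there is $V_i\in\U$ with $\|V_i\hat y_i-\hat x_i\|\le2^{-i}$. Set $X_i=V_1\cdots V_{i-1}\hat x_i$. Then
$$\|X_{i+1}-X_i\|=\|V_i\hat x_{i+1}-\hat x_i\|\le2^{1-i},$$
so $(X_i)$ converges to some $X\in\MM_{k+1,k}(I)$. Since $X_i^*X_i=k\cdot c_i$, we get $X^*X=k\cdot a$.
\end{proof}

\begin{theorem}\label{exact}
Let $x$ and $y$ be matrices over a C$^*$-algebra $A$ with $x\cu y$. For each $k\ge1$ there is a matrix $z$ over $A$ such that
$$y\precsim z\cu y\qquad\text{and}\qquad k\cdot x\precsim(k+1)\cdot z .$$
\end{theorem}

\begin{proof}
After adding zero rows and columns, we may assume that $x,y\in B=\MM_n(A)$. Put $a=|x|^{1/2}$ and $b=y^*y$. Then $a\cu b$ by (C1), and $x\precsim a$ by (C3). Take $X=(X_{ij})$ as in Proposition \ref{embed}, and set
$$h=b+\sum_{i,j}X_{ij}X_{ij}^*,\qquad z=h^{1/4}.$$
Since $z\in\overline{bBb}$, we have $z\cu y$. Applying (C3) to $y$ gives $y\precsim z$. Applying it to each $X_{ij}^*$ gives $X_{ij}\in zB$, so that $X=\big((k+1)\cdot z\big)Y$ for some $Y\in\MM_{k+1,k}(B)$. Therefore
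$$k\cdot x\precsim k\cdot a=X^*\big((k+1)\cdot z\big)Y\precsim(k+1)\cdot z.\qedhere$$
\end{proof}

\section{The simplex of dimension functions}

Every dimension function is a normalized rank function \cite{HL}. Indeed, (R1) and (R2) are clear, and (R3) holds because
$$\begin{pmatrix}1&0\\0&i\end{pmatrix}\begin{pmatrix}x&z\\0&y\end{pmatrix}\begin{pmatrix}1&0\\0&1/i\end{pmatrix}=\begin{pmatrix}x&z/i\\0&y\end{pmatrix}\longrightarrow x\oplus y$$
as the positive integer $i$ tends to infinity. Theorem \ref{exact} allows us to single out the dimension functions by equalities rather than inequalities.

\begin{lemma}\label{criterion}
A rank function $\rk$ on a C$^*$-algebra is a nonnegative multiple of a dimension function, or is zero, if and only if
\begin{equation}\label{face}
\rk(y)=\rk(z)\quad\text{whenever}\quad y\precsim z\cu y .
\end{equation}
\end{lemma}

\begin{proof}
Necessity is clear. Assume \eqref{face}, and let $x\cu y$. For $k\ge1$, take $z$ as in Theorem \ref{exact}. Then
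$$k\rk(x)\le(k+1)\rk(z)=(k+1)\rk(y).$$
Letting $k\to\infty$, we obtain $\rk(x)\le\rk(y)$.
\end{proof}

\begin{theorem}\label{simplex}
For every unital C$^*$-algebra $A$, the set $\DF(A)$ is a closed face of $\PP(A)$, and it is a Choquet simplex.
\end{theorem}

\begin{proof}
Let $C$ be the cone of rank functions satisfying \eqref{face}. By Lemma \ref{criterion}, $\DF(A)=C\cap\PP(A)$, which is closed in $\PP(A)$.

Suppose that $\rk_1$ and $\rk_2$ are rank functions with $\rk_1+\rk_2\in C$, and let $y\precsim z\cu y$. By (R1), both numbers $\rk_i(z)-\rk_i(y)$ are nonnegative. Their sum is zero, so both vanish. Hence $\rk_1,\rk_2\in C$, and $\DF(A)$ is a face.

It follows that the order of $C$ is the restriction of the order on all rank functions, and that a rank function below an element of $C$ lies in $C$. Thus the infimum of two elements of $C$ given by Proposition \ref{lattice} belongs to $C$ and is their infimum there.
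\end{proof}

The Choquet--Meyer theorem now gives the following.

\begin{corollary}
Every dimension function on a unital C$^*$-algebra $A$ is the barycentre of a unique maximal probability measure on $\DF(A)$.
\end{corollary}

\section{Failure of density}

The algebra below is a variant of those in \cite{Vi}, and the use of Euler classes to obstruct comparison is taken from there.

\begin{construction}
We define compact connected manifolds $X_n$ and vector bundles $E_n$ of rank $r_n$ over them. Let $X_1$ be a point and $E_1=\CC$. Put $s_n=2^{n+1}-1$ and
$$X_{n+1}=X_n\times(\CC P^{nr_n})^{s_n},\qquad E_{n+1}=E_n\oplus\bigoplus_{j=1}^{s_n}\CC^{r_n}\otimes\lambda_{n,j}.$$
Here $\lambda_{n,j}$ is the tautological line bundle of the $j$-th new factor, and pullbacks along coordinate projections are omitted from the notation. Thus $r_{n+1}=2^{n+1}r_n$.

Choose $x_n\in X_n$ so that, for each $m$, the projections of the points $x_n$ with $n\ge m$ are dense in $X_m$. Identify the fibre of $E_n$ at $x_n$ with $\CC^{r_n}$. Let $A_n$ be the C$^*$-algebra of continuous sections of $\End(E_n)$, and define unital embeddings
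$$\phi_n\colon A_n\to A_{n+1},\qquad\phi_n(f)=f\oplus\bigoplus_{j=1}^{s_n}f(x_n)\otimes1 .$$
Let $A$ be the inductive limit, and let $p_n\in A_{n+1}\subseteq A$ be the projection onto $\CC^{r_n}\otimes\lambda_{n,1}$.
\end{construction}

\begin{lemma}\label{trace}
The algebra $A$ is simple and has a unique tracial state $\tau$. Moreover, $\tau(p_n)=2^{-n-1}$.
\end{lemma}

\begin{proof}
If $f\in A_m$ is nonzero, its image in $A_n$ is nonzero at $x_n$ for some $n\ge m$. Its image in $A_{n+1}$ then vanishes nowhere, and so generates $A_{n+1}$ as an ideal. Hence $A$ is simple.

The tracial states of $A_n$ are the averages of the normalized fibre traces $\operatorname{tr}$. In particular $A$ has a tracial state, and each one takes the value $r_n/r_{n+1}=2^{-n-1}$ on $p_n$. For $f\in A_n$, the fibre trace of $\phi_n(f)$ is everywhere within $2^{-n}\|f\|$ of $\operatorname{tr}f(x_n)$. So two tracial states of $A$ differ at $f\in A_m$ by at most $2^{1-n}\|f\|$ for all $n\ge m$, and therefore coincide.
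\end{proof}

\begin{lemma}\label{obstruction}
If $1\le k\le n$, then $(k+1)\cdot p_n\not\cu k\cdot1$ over $A$.
\end{lemma}

\begin{proof}
Suppose otherwise. For projections, Cuntz subequivalence is Murray--von Neumann subequivalence, so the relation already holds over $A_L$ for some $L>n$. Put $\lambda=\lambda_{n,1}$, and write $E_L=\lambda^{\oplus r_n}\oplus E'$, where $E'$ is the sum of the other summands in the construction. The range of $p_n$ in $E_L$ contains $\lambda^{\oplus r_n}$. Hence there is a bundle $W$ over $X_L$ with
$$\lambda^{\oplus(k+1)r_n}\oplus W\cong\lambda^{\oplus kr_n}\oplus(E')^{\oplus k}.$$
After tensoring with $\lambda^*$, we see that $(E'\otimes\lambda^*)^{\oplus k}$ is stably isomorphic to $W\otimes\lambda^*$, which has smaller rank. Its top Chern class is therefore zero.

Restrict to a fibre of $X_L\to X_n$. The integral cohomology of this fibre is the polynomial ring in the classes $t_{m,j}=c_1(\lambda_{m,j})$, for $n\le m<L$ and $1\le j\le s_m$, modulo the relations $t_{m,j}^{mr_m+1}=0$. The bundle $E_n$ is trivial on the fibre. Writing $t=t_{n,1}$, the top Chern class thus restricts to
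$$(-t)^{kr_n}\prod_{(m,j)\ne(n,1)}(t_{m,j}-t)^{kr_m}.$$
In this product the monomial $\prod_{(m,j)}t_{m,j}^{kr_m}$ has coefficient $\pm1$. That monomial is nonzero because $k\le n\le m$, and we have a contradiction.
\end{proof}

\begin{theorem}\label{notdense}
The simple, separable, unital AH algebra $A$ has exactly one lower semicontinuous dimension function $d_\tau$. There are $a\in A_+$ and $d\in\DF(A)$ such that $d_\tau(a)\le\frac12$ and $d(a)=1$. In particular, $\LDF(A)$ is not dense in $\DF(A)$.
\end{theorem}

\begin{proof}
The lower semicontinuous dimension functions are the maps $d_\sigma(x)=\lim_i\sigma(|x|^{1/i})$, where $\sigma$ is a normalized $2$-quasitrace \cite[Theorem II.2.2]{BH}. On an exact C$^*$-algebra, every $2$-quasitrace is a trace \cite{Ha}. So $\LDF(A)=\{d_\tau\}$ by Lemma \ref{trace}.

Put $a=\sum_{n\ge1}2^{-n}p_n$. Dimension functions are subadditive, since $x+y\precsim x\oplus y$. By lower semicontinuity,
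$$d_\tau(a)\le\sum_{n\ge1}\tau(p_n)=\tfrac12 .$$

In a nonzero partially ordered abelian group with order-unit $u$, each element $g$ admits a state whose value at $g$ is $\inf\{l/k\mid k\ge1,\ kg\le lu\}$ \cite[Proposition 4.7]{Go}. We apply this to $[a]\in K_0^*(A)$. Since $[a]\le[1]$, it suffices to show that $k[a]\le l[1]$ implies $l\ge k$.

Suppose that $k[a]\le l[1]$ with $l<k$. Applying $d_\tau$ shows that $l\ge1$. We have $k\cdot a\oplus z\cu l\cdot1\oplus z$ for some $z\in\MM_q(A)$. Iterating this relation gives
$$jk\cdot a\cu jl\cdot1\oplus z\cu(jl+q)\cdot1$$
for all $j\ge1$. Take $j=q+1$ and $k'=jl+q$, so that $jk\ge k'+1$. Since $p_n\le2^na$, it follows that $(k'+1)\cdot p_n\cu k'\cdot1$ for every $n$. For $n\ge k'$ this contradicts Lemma \ref{obstruction}.
\end{proof}

\begin{problem}
Which Choquet simplices occur as $\DF(A)$ for a simple unital C$^*$-algebra $A$ with a unique normalized $2$-quasitrace?
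\end{problem}

\section{Regular rank functions}

Throughout this section $K$ is a field. We make the elements of a $K$-algebra regular one at a time. The function $\rho$ in the next proof is modelled on Crawley-Boevey's formula for the dimension of the space of maps into a general representation of a quiver \cite{CB2}.

\begin{proposition}\label{onestep}
Let $R$ be a $K$-algebra, $\rk\in\PP(R)$ and $a\in R$. There are a $K$-algebra homomorphism $\psi\colon R\to R'$ and $\rk'\in\PP(R')$ such that $\rk'\circ\psi=\rk$ and $\psi(a)\in\psi(a)R'\psi(a)$.
\end{proposition}

\begin{proof}
Put $\alpha=\rk(a)\in[0,1]$, let $\dim$ correspond to $\rk$ under \eqref{dictionary}, and set
$$\Lambda=\begin{pmatrix}R&R&R\\0&K&0\\0&0&K\end{pmatrix}.$$
A finitely presented $\Lambda$-module is a triple $P=(M,V_0,V_1)$, consisting of a finitely presented $R$-module and two finite dimensional vector spaces, together with $K$-linear maps $\iota_i\colon V_i\to M$. Define
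$$\chi(P)=\dim M-(1-\alpha)\dim_KV_0-\alpha\dim_KV_1,\qquad\rho(P)=\sup\chi(\overline P),$$
where $\overline P$ runs over the finitely presented quotients of $P$. Then $0\le\rho(P)\le\dim M$.

We claim that $\rho$ is a module rank function on $\Lambda$. Let $P'\to P\to P''\to0$ be exact. Clearly $\rho(P'')\le\rho(P)$. Given a quotient $\overline P$ of $P$, let $\overline P''$ be the cokernel of $P'\to\overline P$. Let $\overline P'$ be the quotient of $P'$ by the submodule generated by the kernels of the two maps $V_i'\to\overline V_i$. These are finitely presented quotients of $P''$ and $P'$, respectively. The sequence $\overline P'\to\overline P\to\overline P''\to0$ is exact, and it is short exact on the vector space components. By \eqref{modrank},
$$\chi(\overline P)\le\chi(\overline P')+\chi(\overline P''),$$
whence $\rho(P)\le\rho(P')+\rho(P'')$. For a direct sum, the reverse inequality follows by taking direct sums of quotients. This proves the claim.

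Let $\ell$ be the length function on $\F(\Lambda)$ corresponding to $\rho$. Let $G$, $G_0$, $G_1$ be the functors that send a triple to $M$, $V_0$, $V_1$. They are represented by $(R,0,0)$, $(R,K,0)$, $(R,0,K)$, where $K\to R$ is the unit map. Hence
$$\ell(G)=1,\qquad\ell(G_0)=\alpha,\qquad\ell(G_1)=1-\alpha .$$
The algebra $R$ acts on $G$. For $x\in\MM_{m,n}(R)$, the kernel of $x\colon G^n\to G^m$ is represented by $(R^n/R^mx,0,0)$, and so $\ell(\im x)=\rk(x)$.

Consider the morphism $\sigma=(a\iota_0,\iota_1)\colon G_0\oplus G_1\to G$. Its kernel is represented by $P=(R,K,K)$, with $\iota_0(1)=1$ and $\iota_1(1)=-a$. We check that $\chi(\overline P)\le0$ for every quotient $\overline P$.
\begin{enumerate}[{\rm (i)}]
\item If $\overline V_0=0$, then $\overline M=0$.
\item If $\overline V_0=\overline V_1=K$, then $\chi(\overline P)\le1-(1-\alpha)-\alpha=0$.
\item If $\overline V_0=K$ and $\overline V_1=0$, then $\overline M$ is a quotient of $R/Ra$, so $\dim\overline M\le1-\alpha$.
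\end{enumerate}
Thus $\ell(\ker\sigma)=0$. Since $\ell(G_0\oplus G_1)=\ell(G)$, the cokernel of $\sigma$ has length zero as well.

Pass to the quotient of $\F(\Lambda)$ by the Serre subcategory of objects of length zero. There $\ell$ induces a length function that vanishes only on zero objects, and $\sigma$ is invertible. Let $R'$ be the endomorphism algebra of $G$ in this category, and let $\psi$ be given by the action of $R$. For a matrix $x$ over $R'$, put $\rk'(x)=\ell(\im x)$.

Axioms (R1) and (R2) are immediate. For (R3), the image of $\left(\begin{smallmatrix}x&z\\0&y\end{smallmatrix}\right)$ projects onto $\im y$, and the kernel of this projection contains $\im x\oplus0$. We have already seen that $\rk'\circ\psi=\rk$.

Finally, let $\pi\colon G_0\oplus G_1\to G_0$ be the projection and put $b=\iota_0\pi\sigma^{-1}\in R'$. Then $\psi(a)b$ is the identity on the image of $a\iota_0$. That image has length $\alpha$ and is contained in $\im\psi(a)$, which also has length $\alpha$. The two images are therefore equal, and $\psi(a)b\psi(a)=\psi(a)$.
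\end{proof}

\begin{theorem}\label{regular}
Let $R$ be an algebra over a field $K$ and let $\rk\in\PP(R)$. There are a von Neumann regular $K$-algebra $S$, a rank function $\rk_S\in\PP(S)$ and a $K$-algebra homomorphism $\psi\colon R\to S$ such that $\rk=\rk_S\circ\psi$.
\end{theorem}

\begin{proof}
Compatible rank functions on a direct system define a rank function on its limit. Well-order $R$ and apply Proposition \ref{onestep} to the images of its elements in turn, taking direct limits at limit ordinals. This gives a homomorphism $R\to R_1$ that preserves ranks and sends every element of $R$ to a regular element. Repeating the construction yields $R\to R_1\to R_2\to\cdots$, and the direct limit $S$ is regular.
\end{proof}

\begin{corollary}
Every dimension function on a unital C$^*$-algebra, whether lower semicontinuous or not, is induced by a homomorphism into a von Neumann regular complex algebra with a rank function.
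\end{corollary}

\end{document}
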